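\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\fC}{\mathfrak C}
\newcommand{\ua}{\underline a}
\newcommand{\DB}{\underline\Omega^0}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\theoremstyle{plain}
\newtheorem{IntroThm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
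\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Cellular Riemann--Roch and standard monomial theory]{A cellular Riemann--Roch theorem and the topology of standard monomial theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that topology decides whether an equisingular Seshadri stratification of a complex projective variety carries a standard monomial theory: the obstructions are the first Betti numbers of certain abelian covers of its links. For stratifications by cells we prove a Riemann--Roch formula in the form of a weighted sum over paths, which answers a question of Seshadri. The obstructions vanish for all normal projective varieties in the moment graph theory of Braden and MacPherson. These varieties have rational singularities, and the sections of their ample line bundles are counted by Lakshmibai--Seshadri paths.
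\end{abstract}

\maketitle

\section{Introduction}

All varieties in this article are defined over $\CC$.

The path model and the standard monomial theory of Schubert varieties have been derived from the action of a reductive or Kac--Moody group. Our purpose is to derive them from the topology of a stratification, and to determine when this is possible.

\subsection{A question of Seshadri}

The sections of an ample line bundle $L$ on a Schubert variety are indexed by Lakshmibai--Seshadri paths (LS-paths). This was conjectured by Lakshmibai \cite{LS} and proved by Littelmann, first as a character formula \cite{L1} and then by constructing a basis of standard monomials \cite{L2}. Chiriv\`i \cite{Chi} deduced a degeneration to a union of toric varieties.

The definition of an LS-path refers only to the cells and to the cap product of their closures with $c_1(L)$. For this reason Seshadri \cite{Ses} asked for a ``cellular Riemann--Roch'' that would explain the character formula. The passage is quoted in \cite[Section 1.2]{CFL}.

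\subsection{Seshadri stratifications}

With this question in mind, Chiriv\`i, Fang and Littelmann \cite{CFL} introduced Seshadri stratifications. Such a stratification consists of subvarieties $X_p\subseteq X\subseteq\mathbb P(V)$, smooth in codimension one and indexed by a poset $A$, and of homogeneous functions $f_p$. The function $f_p$ cuts out on $X_p$ the union of the smaller strata, and it vanishes on $X_q$ unless $q\ge p$. These data define a quasi-valuation $\cV$ with image a fan of monoids $\Gamma\subseteq\QQ^A_{\ge0}$, and $X$ degenerates to the corresponding union of toric varieties. If the monoids are saturated (the stratification is \emph{normal}) and do not depend on an auxiliary order (it is \emph{balanced}), one obtains a standard monomial theory.

For Schubert varieties $\Gamma$ is the set of LS-paths, but the proofs \cite{CFL2,CFL4} use representation theory. The general theory neither computes $\Gamma$ nor says when it is saturated. So it does not tell for which varieties, or for what geometric reason, a path formula holds.

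\subsection{Results}

\subsubsection{A topological criterion}

Let $X$ be normal, let $L$ be ample and put $R=\bigoplus_m H^0(X,L^m)$. Suppose that the open strata form a Whitney stratification and that the $X_p$ are unibranch. We do not need them to be smooth in codimension one; see Definition~\ref{def:strat}.

From the monodromy of the functions $f_p^a$, $a\in\QQ$, we define a set of \emph{paths} $\Pi\subseteq\QQ^A_{\ge0}$ and a family of abelian branched covers of the cones over the $X_p$, the \emph{Kummer covers}. Both are topological invariants. We call the stratification \emph{regular} if, at each point of each Kummer cover, the smooth part of a small neighbourhood has first Betti number zero.

\begin{IntroThm}[Proposition \ref{prop:count}, Theorems \ref{thm:criterion} and \ref{thm:SMT}]\label{A}
The image of $\cV$ lies in $\Pi$, and $\dim R_m$ is at most the number of paths of degree $m$. The following are equivalent:
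\begin{enumerate}
\item[i)] the stratification is regular;
\item[ii)] $\dim R_m$ equals the number of paths of degree $m$ for all $m$;
\item[iii)] all Kummer covers have rational singularities.
\end{enumerate}
In this case $R$ has a basis indexed by $\Pi$ and compatible with all strata, every $X_p$ is normal with rational singularities, and $H^i(X_p,L^m)=0$ for $i>0$ and $m\ge0$.
\end{IntroThm}

A condition on first Betti numbers thus forces vanishing in all degrees. No assumption is made on the poset. We deduce a necessary and sufficient condition for such a Seshadri stratification to be normal (Corollary~\ref{cor:normal}).

\subsubsection{Cells}

A \emph{cellular variety} is an irreducible projective variety with a Whitney stratification by affine spaces. A line bundle $L$ on it defines integers $b_{p,q}$, the bonds, by
\[
c_1(L)\cap[X_p]=\sum_q b_{p,q}[X_q],
\]
where $q$ runs over the elements covered by $p$. We call $L$ \emph{positive} if it is ample and all bonds are positive. In this setting the elements of $\Pi$ are LS-paths (Definition~\ref{def:LS}).

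\begin{IntroThm}[Theorem \ref{thm:cells}]\label{B}
Let $X$ be a normal cellular variety with unibranch cell closures, and let $L$ be positive. Then $h^0(X,L^m)$ is at most the number of LS-paths of degree $m$. Equality holds for all $m$ if and only if the stratification is regular. In this case $L$ is very ample, and $R$ has a basis of standard monomials with quadratic straightening relations.
\end{IntroThm}

Regularity cannot be omitted: a del Pezzo surface of degree one can have the same cells and bonds as $\mathbb P^2$ (Section~\ref{ex:E8}). A Riemann--Roch formula valid for all cellular varieties therefore needs local terms. Let $\Lambda_{p,q}$ be the part of the cell $p$ lying in a small ball around a point of the cell $q$. Let $\cL^a$ be the local system spanned by the branches of $f_p^a$, and put
\begin{equation}\label{eq:c}
c_{p,q}(a)=\sum_i(-1)^i\dim\gr_F^0H^i(\Lambda_{p,q},\cL^a).
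\end{equation}

\begin{IntroThm}[Cellular Riemann--Roch, Theorem \ref{thm:RR}]\label{C}
For every cellular variety $X$, every positive line bundle $L$ and every $m\ge1$,
\[
\chi(X,\DB_X\otimes L^m)=\sum_{\substack{p_1>\dots>p_k\\ 0<s_1<\dots<s_{k-1}<m}}\ \prod_{i=1}^{k-1}c_{p_i,p_{i+1}}(s_i).
\]
\end{IntroThm}

Here $\DB_X$ is the Du Bois complex, which equals $\cO_X$ if $X$ is smooth or has rational singularities. For unibranch cell closures, keeping only the term $i=0$ in \eqref{eq:c} turns the right hand side into the number of LS-paths. Theorems~\ref{B} and~\ref{C} together are our answer to Seshadri's question.

\subsubsection{Torus actions}

If the strata have conical slices, regularity amounts to the rationality of certain curves attached to the intervals of length two (Theorem~\ref{thm:two}). This is automatic for the varieties of Braden and MacPherson \cite[Section 1.1]{BM}.

\begin{IntroThm}[Theorem \ref{thm:BM}]\label{D}
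Let a torus act on a normal cellular variety $X$, preserving the cells. Suppose that there are finitely many one-dimensional orbits and that all fixed points are attractive. Then all cell closures are normal and have rational singularities. Every ample line bundle $L$ is very ample, has a Koszul section ring and defines a normal and balanced Seshadri stratification. The character of $H^0(X_p,L)$ is given by the LS-path formula.
\end{IntroThm}

\subsection{Methods and earlier work}

We filter $R$ by Rees valuations, an idea of Knutson \cite{Kn1} that is developed in \cite{CFL}. These works, and \cite{Kn2} for torus actions, give the leading term of the Hilbert function. The exact count requires that functions on the boundary of a stratum can be extended with prescribed growth. We show that this is equivalent to the seminormality of the boundaries of the Kummer covers, and we deduce the seminormality from the vanishing of $b_1$.

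A relation in the opposite direction, from normality to $b_1=0$ for Milnor fibres, is due to Greuel and Steenbrink \cite{GS}. Our passage to rational singularities uses a theorem of Schwede \cite{Sch}. The proof of Theorem~\ref{C} follows the jumps of a Hodge filtration under twisting by $f^a$. This mechanism is known from Budur--Saito \cite{BS} and Davis--Vilonen \cite{DV}. On flag varieties there are related Chevalley formulas \cite{PR,MNS}. The quadratic straightening relations are obtained as for LS-algebras \cite{Chi,CFL3}.

Unlike \cite{CFL}, we treat only characteristic zero and only Whitney stratifications.

\subsection{Outline of the article}

Section~\ref{sec:strat} introduces paths and Kummer covers, and Section~\ref{sec:val} relates them to the quasi-valuation. Section~\ref{sec:hodge} collects the Hodge theory. The criterion is proved in Section~\ref{sec:crit} and applied to standard monomials in Sections~\ref{sec:SMT} and~\ref{sec:cells}. Section~\ref{sec:RR} contains the Riemann--Roch theorem, Section~\ref{sec:torus} treats torus actions, and Section~\ref{sec:ex} gives examples.

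\section{Stratifications, paths and Kummer covers}\label{sec:strat}

\subsection{Conventions}

\begin{definition}\label{def:strat}
A \emph{polarized stratification} of an irreducible projective variety $X$ consists of
\begin{enumerate}
\item a finite Whitney stratification $X=\bigsqcup_{p\in A}C_p$ into smooth irreducible locally closed subvarieties, with closures $X_p$;
\item an ample line bundle $L$;
\item for each $p$, a section $f_p$ of a positive power $L^{\deg f_p}$ on the normalization of $X_p$, whose zero set is the preimage of $X_p\setminus C_p$.
\end{enumerate}
It is \emph{unibranch} if $X$ is normal and every $X_p$ is analytically irreducible at all its points.
\end{definition}

A Seshadri stratification whose open strata form a Whitney stratification is an example. \emph{Except in Section~\ref{sec:RR}, all polarized stratifications are assumed to be unibranch.}

The set $A$ is ordered by inclusion of the $X_p$. Put $R=\bigoplus_{m\ge0}H^0(X,L^m)$ and $\hat X=\Spec R$. This cone is stratified by the $\CC^*$-bundles $O_p\to C_p$ and by its vertex $O_o$. We set $\hat A=A\cup\{o\}$, $\ell(p)=\dim C_p$ and $\ell(o)=-1$.

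Let $R_p$ be the section ring of $L$ on the normalization of $X_p$. Then $Z_p=\Spec R_p$ maps homeomorphically onto the closure of $O_p$. We regard the $O_q$ with $q\le p$ as subvarieties of $Z_p$. The boundary $Z_p\setminus O_p$ is the zero set of $f_p$. So $p$ covers $q$ exactly when $O_q$ has codimension one in $Z_p$. In this case $\ord_q$ denotes the vanishing order along $O_q$, and $b_{p,q}=\ord_q f_p$ is the \emph{bond}.

For $q<p$ in $\hat A$, the \emph{link} $\Lambda_{p,q}$ is the intersection of $O_p$ with a small ball around a point of $O_q$. It is connected by the unibranch assumption. Whitney stratifications are topologically locally trivial \cite[Part I, Chapter 1]{GM}. Hence the homotopy type of $\Lambda_{p,q}$ and the image of its fundamental group in $H_1(O_p,\ZZ)$ do not depend on the point. We have $\Lambda_{p,o}\simeq O_p$. If $p$ covers $q$, then $\Lambda_{p,q}$ is homotopy equivalent to a circle, the \emph{meridian}, on which $f_p$ has winding number $b_{p,q}$.

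\subsection{Characters and their specializations}

A \emph{character on $O_p$} is a homomorphism $\psi:\pi_1(O_p)\to\CC^*$ of finite order. For $a\in\QQ$, the monodromy of $f_p^a$ is such a character, denoted by $\kappa_p^a$. We say that $\psi$ is \emph{unramified at} $q<p$ if it is trivial on $\pi_1(\Lambda_{p,q})$. At $q=o$ this means that $\psi$ is trivial.

A finite group $G$ of characters defines a connected \'etale cover of $O_p$, whose Galois group $\Delta$ is dual to $G$. Let $Z_p^G$ be the normalization of $Z_p$ in this cover. The stabilizer of any point above $O_q$ is the image $I$ of $\pi_1(\Lambda_{p,q})$ in $\Delta$. So $Z_p^G/I\to Z_p$ is \'etale near $O_q$, and the reduced preimage of $O_q$ in $Z_p^G$ is a principal $\Delta/I$-bundle.

Each $\psi\in G$ that is unramified at $q$ therefore defines a character $\psi_q$ on $O_q$, independent of $G$. The map $\psi\mapsto\psi_q$ is a homomorphism; let $G_q$ be its image. The irreducible components of the preimage of $\overline{O}_q$ in $Z_p^G$ all have normalization $Z_q^{G_q}$. Looking at the cyclic cover defined by $\psi$, one sees for $s<r<p$:
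\begin{equation}\label{eq:trans}
\begin{gathered}
\text{if $\psi$ is unramified at $s$, then $\psi$ is unramified at $r$,}\\
\text{$\psi_r$ is unramified at $s$, and $(\psi_r)_s=\psi_s$.}
\end{gathered}
\end{equation}

\begin{definition}\label{def:path}
Let $\ua=\sum_{i=1}^k a_ie_{p_i}\in\QQ^A$, with $p_1>\dots>p_k$ and all $a_i>0$. Put
\begin{equation}\label{eq:rec}
\psi_1=\kappa_{p_1}^{-a_1},\qquad \psi_{i+1}=(\psi_i)_{p_{i+1}}\,\kappa_{p_{i+1}}^{-a_{i+1}}.
\end{equation}
We call $\ua$ \emph{admissible} if this makes sense, that is, if $\psi_i$ is unramified at $p_{i+1}$ for all $i<k$. Then $\psi_{\ua}:=\psi_k$ is called a \emph{Kummer character}. If moreover $\psi_{\ua}$ is trivial, $\ua$ is a \emph{path}. The zero vector is also a path.

The set of paths is denoted by $\Pi$. The degree of $\ua$ is $\sum a_i\deg f_{p_i}$, and $\Pi_m$ is the set of paths of degree $m$.
\end{definition}

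The recursion depends only on the $a_i$ modulo $\ZZ$. So the Kummer characters include the trivial ones, and they are stable under powers, under multiplication by $\kappa_p^a$ and under $\psi\mapsto\psi_q$. A \emph{Kummer cover} is a variety $Z_p^G$ where $G$ consists of Kummer characters. In that case $Z_q^{G_q}$ is again a Kummer cover.

\subsection{Regularity}

For a point $z$ of a normal variety $Z$, let $\beta(Z,z)$ be the first Betti number of the smooth part of a small conical neighbourhood of $z$.

\begin{definition}
Let $q<p$ in $\hat A$. The pair $(p,q)$ is \emph{regular} if $\beta(Z_p^G,z)=0$ for every Kummer cover $Z_p^G$ and every point $z$ above $O_q$. The stratification is \emph{regular} if all pairs are.
\end{definition}

\begin{rem}\label{rem:top}
Let $H$ be the kernel of $\pi_1(\Lambda_{p,q})\to\Delta$. On a complex manifold, adding a divisor kills its meridians, and subsets of codimension two do not affect $\pi_1$. So $\beta(Z_p^G,z)$ is the dimension of $H^{\rm ab}\otimes\QQ$ modulo those elements of $H$ that are conjugate in $\pi_1(\Lambda_{p,q})$ to a power of a meridian. Thus $\Pi$ and regularity depend only on the stratified topological space $\hat X$ and on the classes of the $f_p$ in $H^1(O_p,\ZZ)$. The pair $(p,q)$ is regular if $\pi_1(\Lambda_{p,q})$ is abelian and the meridians generate a subgroup of finite index. This is the case when $p$ covers $q$.
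\end{rem}

\begin{lemma}\label{lem:beta}
Let $\mu:Y\to Z$ be a projective birational morphism of normal varieties. Then $b_1(\mu^{-1}(z))\le\beta(Z,z)$, with equality if $Y$ is smooth. If $Z$ has rational singularities, then $\beta(Z,z)=0$.
\end{lemma}

\begin{proof}
Let $B$ be a small neighbourhood of $z$, so that $U=\mu^{-1}(B)$ retracts onto the fibre. The complement $U_0$ of a suitable proper analytic subset of $U$ is isomorphic to $B_{\rm reg}$ minus a subset of codimension at least two. Since $U$ is normal, $\pi_1(U_0)\to\pi_1(U)$ is onto. This gives the inequality.

If $Y$ is smooth, the divisors in $U\setminus U_0$ are exceptional. By the negativity lemma their classes in $H^2(U,\QQ)$ are linearly independent, and the Gysin sequence gives $b_1(U)=b_1(U_0)$. Finally, the exponential sequence embeds $R^1\mu_*\ZZ$ in $R^1\mu_*\cO_Y^{\rm an}$, which vanishes for rational singularities.
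\end{proof}

\section{The quasi-valuation and an upper bound}\label{sec:val}

In this section we show that the values of the quasi-valuation are paths, and we identify the reason why a path can fail to be a value. Fix a total order $\prec$ on $\hat A$ refining the partial order. We order $\QQ^A$ lexicographically, the $\prec$-largest coordinate being compared first.

\subsection{Two filtrations}

For a character $\psi$ on $O_p$, let $M(\psi)$ be the $\psi$-eigenspace of $\CC[Z_p^G]$, for any $G\ni\psi$. Let $M^\circ(\psi)$ be the subspace of functions vanishing above the boundary. For $p=o$ both spaces are $\CC$. A finite cover of $\CC^*$ acts on $Z_p^G$, so these spaces are $\QQ_{\ge0}$-graded with pieces of finite dimension.

We view their elements as multivalued functions on $O_p$. By normality, such a function lies in $M(\psi)$ if and only if its rational orders $\ord_q$ along all boundary divisors are $\ge0$. It lies in $M^\circ(\psi)$ if and only if they are all $>0$.

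The first filtration is by strata. For $q\le p$, let $F_q\subseteq M(\psi)$ consist of the functions vanishing above all $O_r$ with $r<p$ and $r\prec q$. Thus $F_o=M(\psi)$ and $F_p=M^\circ(\psi)$. For $q<p$, restriction to a component above $O_q$ is a graded map
\[
\rho_q:F_q\longrightarrow M^\circ(\psi_q),
\]
whose kernel is the next step of the filtration. If $\psi$ is ramified at $q$, all elements of $M(\psi)$ vanish above $O_q$, and we set $M^\circ(\psi_q)=0$. We call $\psi$ \emph{exact} if all $\rho_q$ are surjective.

The second filtration is by the Rees order. For $0\ne h\in M^\circ(\psi)$ put
\[
\alpha(h)=\min\{\ord_q(h)/b_{p,q}\mid p\text{ covers }q\}>0 .
\]
For $a>0$, multiplication by $f_p^{-a}$ identifies $\{\alpha\ge a\}$ with $M(\psi\kappa_p^{-a})$, and $\{\alpha>a\}$ with $M^\circ(\psi\kappa_p^{-a})$.

\subsection{The quasi-valuation}

Let $\fC$ be a maximal chain in $A$. The flag of subvarieties of $\hat X$ indexed by $\fC\cup\{o\}$ defines a valuation of $\CC(\hat X)$. We normalize it as in \cite[Section 6]{CFL} to a valuation $\cV_\fC$ with values in $\QQ^\fC\subseteq\QQ^A$. Namely, if $p>r$ are the first two members of the flag, the coordinate of $\cV_\fC(g)$ at $p$ is $a=\ord_r(g)/b_{p,r}$, and one continues with the multivalued function $gf_p^{-a}$ restricted to $Z_r$. The value group of $\cV_\fC$ contains $\ZZ^\fC$, with index the product of the bonds along $\fC\cup\{o\}$. The quasi-valuation of \cite{CFL} is $\cV=\min_\fC\cV_\fC$.

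Now apply the two filtrations alternately to $0\ne g\in R$. Let $p_1$ be the $\prec$-first stratum on which $g$ does not vanish identically, and stop if $p_1=o$. Otherwise the restriction $h$ of $g$ to $Z_{p_1}$ vanishes on the boundary. Put $a_1=\alpha(h)$ and repeat with $hf_{p_1}^{-a_1}$, which does not vanish on the whole boundary. The procedure ends at the vertex, and its output $\sum a_ie_{p_i}$ is a path by construction.

\begin{lemma}\label{lem:V}
The output $\ua$ satisfies $\cV_\fC(g)\ge\ua$ for all $\fC$, with equality if $\supp\ua\subseteq\fC$. Hence $\cV(g)=\ua\in\Pi$, and $\cV$ is additive on functions whose values are supported in a common chain.
\end{lemma}

\begin{proof}
We prove the first claim for any nonzero $h\in M(\psi)$ on $Z_p$ and any maximal chain $\fC$ descending from $p$. Let $q$ be the $\prec$-first stratum on which $h$ does not vanish identically, and let $q'$ be the smallest such member of $\fC\cup\{o\}$. We use induction on $q$.

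If $q'=o$, both vectors are zero. Otherwise $q\neq o$, and the first nonzero coordinate of $\cV_\fC(h)$ is at $q'$ and is positive. If $q\prec q'$, the inequality is strict and $q\notin\fC$.

If $q=q'$, restrict $h$ to $Z_q$ and let $r$ be the next member of $\fC\cup\{o\}$. The coordinates at $q$ are $\ord_r(h)/b_{q,r}\ge\alpha(h)$. If this inequality is strict, $hf_q^{-\alpha(h)}$ vanishes on $\overline O_r$, so the output is not supported in $\fC$. If it is an equality, we apply the induction hypothesis to $hf_q^{-\alpha(h)}$.

For additivity, let $\fC$ contain both supports. Then $\cV(g)+\cV(g')\le\cV(gg')\le\cV_\fC(gg')=\cV(g)+\cV(g')$.
\end{proof}

\begin{proposition}\label{prop:count}
We have $\dim R_m\le\#\Pi_m<\infty$. The following are equivalent: equality holds for all $m$; equality holds for all large $m$; all Kummer characters are exact.
\end{proposition}

\begin{proof}
Let $e(\psi,\delta)$ be the sum of the dimensions of the cokernels of the $\rho_q$ in degree $\delta$. The two filtrations give
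\begin{align*}
\dim\bigl(M(\psi)/M^\circ(\psi)\bigr)_\delta&=\sum_{q<p}\dim M^\circ(\psi_q)_\delta-e(\psi,\delta),\\
\dim M^\circ(\psi)_\delta&=\sum_{a>0}\dim\bigl(M(\psi\kappa_p^{-a})/M^\circ(\psi\kappa_p^{-a})\bigr)_{\delta-a\deg f_p}.
\end{align*}
By \eqref{eq:trans}, a character that is unramified somewhere is trivial on a meridian. This confines $a$ to a discrete set. So the sums are finite, and so is $\Pi_m$. Starting from $R=M(1)$ and iterating, we get
\[
\#\Pi_m-\dim R_m=e(1,m)+\sum_{\ua\ \text{admissible}}e(\psi_{\ua},m-\deg\ua).
\]
This proves the inequality, and equality if all Kummer characters are exact.

Conversely, suppose $e(\psi_{\ua},\delta)>0$. The monodromy along an orbit of the unit circle shows that $\delta+\deg\ua$ is an integer. Adding positive integers to $a_1$ does not change $\psi_{\ua}$. So the inequality is strict for infinitely many $m$.
\end{proof}

\section{Tools from Hodge theory}\label{sec:hodge}

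For a reduced quasi-projective scheme $Z$ and a closed subset $\Sigma$, let $\DB_{Z,\Sigma}$ be the Du Bois complex of the pair, and put $\DB_Z=\DB_{Z,\emptyset}$. One says that $Z$ is Du Bois if $\cO_Z\to\DB_Z$ is an isomorphism. We use the following results. See also \cite[Chapter 6]{Ko} and \cite[Sections 2 and 3]{Pa}.

\begin{enumerate}
\item[(H1)] There is an exact functor $\Omega^0=\gr_F^0\mathrm{DR}$ from complexes of mixed Hodge modules on $Z$ to $D^b_{\rm coh}(Z)$. It commutes with proper direct images. For the inclusion $j$ of $Z\setminus\Sigma$ one has $\Omega^0(j_!\QQ)=\DB_{Z,\Sigma}$ \cite{Sa1}, \cite[Theorem 4.2]{Sa2}.
\item[(H2)] The complex $\DB_{Z,\Sigma}$ lies in degrees $\ge0$. Its $\cH^0$ is the sheaf of functions on the seminormalization of $Z$ that vanish on $\Sigma$ \cite[Section 5]{Sa2}. Finite quotients of smooth varieties and of normal crossing varieties are Du Bois. If $Z$ and $\Sigma$ are Du Bois, then $\DB_{Z,\Sigma}$ is the ideal sheaf $\cI_\Sigma$.
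\item[(H3)] Let $j:U\to Y$ be the complement of a simple normal crossing divisor in a smooth variety, and let $\mathbb V$ be a polarizable variation of Hodge structure on $U$. Then $\Omega^0(j_!\mathbb V)$ is $\gr_F^0$ of the logarithmic de Rham complex of Deligne's extension of $\mathbb V$ with residues in $(0,1]$ \cite[3.11]{Sa1}.
\item[(H4)] If a Cartier divisor $D\subset Z$ is Du Bois and $Z\setminus D$ is smooth, then $Z$ has rational singularities \cite[Theorem 5.1]{Sch}.
\end{enumerate}

\begin{lemma}\label{lem:leray}
Let $\mu:E\to D$ be a projective morphism of reduced quasi-projective schemes whose fibres are nonempty, connected and have $b_1=0$. If $\cH^1(\DB_D)=0$, then $R^1\mu_*\DB_E=0$.
\end{lemma}

\begin{proof}
The cone $K$ of $\QQ_D\to R\mu_*\QQ_E$ has its ordinary cohomology sheaves in degrees $\ge2$. Stratify $D$ so that they are locally constant. Then $K$ is an iterated extension of objects $j_!\mathbb V[-i]$ with $i\ge2$. Here $j$ is the inclusion of a smooth stratum, and $\mathbb V$ is a polarizable variation of Hodge structure placed in degree zero. Factor $j$ as an open embedding as in (H3) followed by a proper map. By (H1) and (H3), $\Omega^0(j_!\mathbb V)$ lies in degrees $\ge0$. Hence $\Omega^0(K)$ lies in degrees $\ge2$, and $\cH^1(\DB_D)\to R^1\mu_*\DB_E$ is surjective.
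\end{proof}

\section{The criterion}\label{sec:crit}

\begin{theorem}\label{thm:criterion}
For a unibranch polarized stratification, the following are equivalent:
\begin{enumerate}
\item[i)] it is regular;
\item[ii)] $\dim R_m=\#\Pi_m$ for all $m$;
\item[iii)] all Kummer covers have rational singularities.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:beta}, iii) implies i). By Proposition~\ref{prop:count}, ii) says that all Kummer characters are exact.

\smallskip\noindent\emph{Step 1. Large covers.}
For each $p$ fix a projective resolution of $Z_p$ that is an isomorphism over $O_p$ and has simple normal crossing boundary. Let $m_i>0$ be the orders of $f_p$ along the boundary components. For a Kummer cover $Z=Z_p^G$, let $Y$ be the normalization of this resolution in $\CC(Z)$, and let $\mu:Y\to Z$ be the induced map. Let $D\subset Z$ and $E\subset Y$ be the reduced boundaries. Locally $(Y,E)$ is a finite quotient of a normal crossing pair. So $Y$ has rational singularities, $E$ is Du Bois, and
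\[
\DB_{Z,D}=R\mu_*\cI_E .
\]

Call $Z$ \emph{large} if there is a function $t\in\CC[Z]$ whose divisor on $Y$ is $E$. Then $\cI_E\cong\cO_Y$, and $D$ is the Cartier divisor of $t$.

Every Kummer cover is a quotient of a large one. Indeed, let $N$ be divisible by all $m_i|G|$ and adjoin $\kappa_p^{1/N}$ to $G$. The ramification index along the $i$-th component becomes $N/m_i$, so $t=f_p^{1/N}$ has simple zeros. Since $\cI_E$ is the invariant part of the corresponding sheaf for the larger group, the vanishing of $R^i\mu_*\cI_E$ descends to quotients. So do rational singularities.

\smallskip\noindent\emph{Step 2. The boundary.}
Let $Z=Z_p^G$. Suppose that $R^1\mu_*\cI_E=0$ for all Kummer covers of all $Z_q$ with $q<p$. We claim:
\begin{enumerate}
\item[(a)] $\cH^1(\DB_D)=0$. If $R^i\mu_*\cI_E=0$ for all $i>0$ and all these covers, then $\DB_D$ is concentrated in degree zero.
\item[(b)] $D$ is seminormal if and only if all $\psi\in G$ are exact.
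\end{enumerate}
For $q<p$, let $D_{\prec q}\subseteq D_{\preceq q}$ be the preimages in $D$ of the unions of the strata $O_r$ with $r\prec q$ and with $r\preceq q$. They are closed, and there are exact triangles
\[
\DB_{D,D_{\preceq q}}\longrightarrow\DB_{D,D_{\prec q}}\longrightarrow\DB_{D_{\preceq q},D_{\prec q}}\xrightarrow{\ +1\ }.
\]
By (H1), the third term is the finite direct image of a sum of copies of the complex $R\mu_*\cI_E$ belonging to $Z_q^{G_q}$, one for each component above $O_q$. For $q=o$ it is $\CC$. This gives (a) by descending induction on $q$.

It also shows that the first terms have no $\cH^1$. So the triangles give short exact sequences on $\cH^0$. By (H2), the coordinate ring of the seminormalization of $D$ has a finite filtration whose $q$-th graded piece is $\bigoplus_{\psi\in G}M^\circ(\psi_q)$. On the subring
\[
\CC[D]=\bigoplus_{\psi\in G}M(\psi)/M^\circ(\psi)
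\]
it induces the filtration $F_q$, whose graded pieces are the images of the maps $\rho_q$. This proves (b).

\smallskip\noindent\emph{Step 3. Proof that i) implies ii).}
We show by induction on $p$ that $R^1\mu_*\cI_E=0$ and that all $\psi\in G$ are exact. By Step 1 we may assume that $Z$ is large.

The fibres of $E\to D$ are fibres of $\mu$. They are connected because $Z$ is normal, and they have $b_1=0$ by i) and Lemma~\ref{lem:beta}. So (a) and Lemma~\ref{lem:leray} give $R^1\mu_*\cO_E=0$. Consider the exact sequence
\[
\cO_Z\longrightarrow\mu_*\cO_E\longrightarrow R^1\mu_*\cO_Y\xrightarrow{\ t\ }R^1\mu_*\cO_Y\longrightarrow R^1\mu_*\cO_E=0 .
\]
The coherent sheaf $R^1\mu_*\cO_Y$ is supported on $\{t=0\}$, and $t$ acts on it surjectively. Hence it is zero, and so is $R^1\mu_*\cI_E$.

It follows that $\cO_D\to\mu_*\cO_E$ is surjective. As $E$ is seminormal, $\mu_*\cO_E$ contains the structure sheaf of the seminormalization of $D$. Thus $D$ is seminormal, and (b) gives exactness.

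\smallskip\noindent\emph{Step 4. Proof that ii) implies iii).}
We show by induction on $p$ that $Z$ has rational singularities and that $R^i\mu_*\cI_E=0$ for all $i>0$. Again we may assume that $Z$ is large. By (a) and (b), the Cartier divisor $D$ is Du Bois. Its complement is \'etale over $O_p$, hence smooth. So $Z$ has rational singularities by (H4). Therefore $R^i\mu_*\cI_E\cong R^i\mu_*\cO_Y=0$ for $i>0$.
\end{proof}

\section{Standard monomial theory}\label{sec:SMT}

\subsection{A basis compatible with the strata}

\begin{theorem}\label{thm:SMT}
Suppose that the stratification is regular.
\begin{enumerate}
\item[i)] There is a homogeneous basis $\{x_{\ua}\mid\ua\in\Pi\}$ of $R$ with $\cV(x_{\ua})=\ua$ for every choice of $\prec$. In particular, $\cV$ has image $\Pi$ and one-dimensional leaves.
\item[ii)] The $x_{\ua}$ with support in $\{q\le p\}$ restrict to a basis of $R_p$. All others vanish on $X_p$.
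\item[iii)] Every $X_p$ is normal. Both $X_p$ and $\Spec R_p$ have rational singularities, and $H^i(X_p,L^m)=0$ for $i>0$ and $m\ge0$.
\item[iv)] Scheme-theoretic intersections of unions of the $X_p$ are reduced.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition ii) of Theorem~\ref{thm:criterion} does not involve $\prec$. So the Kummer characters are exact for every total order. Given $q$, choose one in which all $r\not\ge q$ precede $q$. We see that for a Kummer character $\psi$, every homogeneous element of $M^\circ(\psi_q)$ has a homogeneous lift to $M(\psi)$ that vanishes on all strata $r\not\ge q$.

Let $\ua$ be a path, with characters $\psi_i$ as in \eqref{eq:rec}. Start with the constant $h_{k+1}=1$ at the vertex. Lift $h_{i+1}$ to $M(\psi_i)$ in the way just described, and multiply by $f_{p_i}^{a_i}$ to get $h_i$. Finally lift $h_1$ to an element $x_{\ua}\in R$, and put $x_0=1$. For any order, the procedure of Section~\ref{sec:val} undoes these steps, so $\cV(x_{\ua})=\ua$. Functions with distinct values are linearly independent, and counting dimensions gives i).

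By construction $x_{\ua}$ vanishes on $X_p$ unless $p_1\le p$. A nonzero combination of the remaining basis elements has a value supported in $\{q\le p\}$, so it does not vanish on $X_p$. Now use an order in which $\{q\le p\}$ comes first. Exactness of the trivial character shows that $R\to R_p$ is surjective on the graded pieces of the filtration by strata. Hence it is surjective, which proves ii).

Thus $Z_p\to\hat X$ is a closed embedding, and $X_p$ is normal. The cone $Z_p$ is a Kummer cover, so it has rational singularities. The same then holds for $X_p$ and for the total space of $L^{-1}|_{X_p}$. This total space is proper and birational over $Z_p$. So its structure sheaf has no higher cohomology, which is the vanishing in iii).

By ii), the ideal of a union of the $X_p$ is spanned by the basis elements whose support is not contained in the corresponding lower set of $A$. This gives iv).
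\end{proof}

\subsection{Normal Seshadri stratifications}

Call the stratification \emph{transitive} if the converse of \eqref{eq:trans} holds for Kummer characters: if $\psi$ is unramified at $r$ and $\psi_r$ is unramified at $s\in\hat A$, then $\psi$ is unramified at $s$. This is again a topological condition.

\begin{coro}\label{cor:normal}
Consider a Seshadri stratification of a normal variety $X\subseteq\mathbb P(V)$ whose open strata form a Whitney stratification with unibranch closures. It is normal if and only if it is regular and transitive and $X$ is projectively normal. In this case it is balanced and $\Gamma=\Pi$.
\end{coro}

\begin{proof}
For a maximal chain $\fC$, run the recursion \eqref{eq:rec} along all of $\fC$, with arbitrary rational $a_i$. The vectors for which it makes sense and ends in the trivial character form a lattice $P_\fC\supseteq\ZZ^\fC$. Each step determines one coordinate modulo $b^{-1}\ZZ$, where $b$ is the bond. So the index of $\ZZ^\fC$ is the product of the bonds. By \eqref{eq:trans},
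\[
\Pi\cap\QQ^\fC\subseteq P_\fC\cap\QQ_{\ge0}^\fC .
\]

Equality holds for all $\fC$ if and only if the stratification is transitive. Indeed, transitivity allows us to skip the zero coordinates. If it fails for $\psi_{\ua}$, $r$ and $s$, choose $\fC$ through $\supp\ua$, $r$ and $s$, and complete $\ua$ to an element of $P_\fC$ by positive coordinates at $s$ and below. The result is not a path. Together with Theorem~\ref{thm:SMT}, this proves the ``if'' part and the last sentence.

Suppose now that the stratification is normal. Let $R'\subseteq R$ be the homogeneous coordinate ring, so that $\Gamma=\cV(R'\setminus0)\subseteq\Pi$. We claim that $\Gamma\cap\QQ^\fC$ generates the value group of $\cV_\fC$.

Put $f=\prod_{p\in\fC}f_p$. Let $\fC'\neq\fC$ be a maximal chain that agrees with $\fC$ down to $p$ and no further. Then $\cV_{\fC'}$ and $\cV_\fC$ agree in the coordinates above $p$. At $p$ the coordinate of $\cV_{\fC'}(f)$ is larger than that of $\cV_\fC(f)$, because the next extremal function of $\fC$ vanishes on the next stratum of $\fC'$. Hence $\cV(gf^n)=\cV_\fC(gf^n)$ for any $0\neq g\in R'$ and $n\gg0$. This proves the claim.

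The value group is thus contained in $P_\fC$. The two have the same index over $\ZZ^\fC$, so they are equal. Saturation now gives $\Gamma\cap\QQ^\fC=P_\fC\cap\QQ^\fC_{\ge0}$. So $\Gamma=\Pi$ and the stratification is transitive. Finally $\#\Pi_m=\dim R'_m\le\dim R_m\le\#\Pi_m$. Hence $R'=R$, and the stratification is regular.
\end{proof}

\section{Cells and Lakshmibai--Seshadri paths}\label{sec:cells}

Let $X$ be a cellular variety and $L$ a line bundle. On each cell $L$ has a nowhere vanishing section $f_p$, unique up to a scalar. Its divisor represents $c_1(L)\cap[X_p]$. Suppose that $L$ is positive. If some $X_p$ has several branches along a boundary divisor, we understand by this that $f_p$ vanishes on each of them. Then the $f_p$ define a polarized stratification with $\deg f_p=1$. In this section it is assumed to be unibranch.

For any $q<p$ in $A$, let $b_{p,q}$ be the positive generator of the group of winding numbers of $f_p$ on $\Lambda_{p,q}$. For a covering relation this is the bond.

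\begin{definition}\label{def:LS}
An \emph{LS-path} of degree $m\in\ZZ_{>0}$ consists of a chain $p_1>\dots>p_k$ in $A$ and rational numbers $0=s_0<s_1<\dots<s_k=m$ with $s_i\,b_{p_i,p_{i+1}}\in\ZZ$ for $1\le i<k$. We identify it with the vector $\sum(s_i-s_{i-1})e_{p_i}$.
\end{definition}

\begin{lemma}\label{lem:LS}
The nonzero elements of $\Pi$ are the LS-paths. The Kummer covers are obtained by adjoining a root $f_p^{1/N}$ to $R_p$ and normalizing. For $s<r<p$ in $A$, the number $b_{p,s}$ divides $\gcd(b_{p,r},b_{r,s})$. The stratification is transitive if and only if these two numbers are always equal.
\end{lemma}

\begin{proof}
We have $O_p\cong C_p\times\CC^*$. So every character is of the form $\kappa_p^a$, and it is determined by its value $e^{2\pi ia}$ on an orbit of the unit circle. It is unramified at $q\in A$ if and only if $ab_{p,q}\in\ZZ$. In that case $(\kappa_p^a)_q=\kappa_q^a$, since an orbit in $O_q$ is a limit of orbits in $O_p$. Hence $\psi_i=\kappa_{p_i}^{-s_i}$ in \eqref{eq:rec}. The divisibility is \eqref{eq:trans}. Transitivity at the vertex is automatic, and the other claims follow.
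\end{proof}

A monomial $x_{\ua_1}\cdots x_{\ua_m}$ with all $\ua_i\in\Pi_1$ is \emph{standard} if, after reordering, $\min\supp\ua_i\ge\max\supp\ua_{i+1}$ for all $i$.

\begin{theorem}\label{thm:cells}
The number of LS-paths of degree $m$ is at least $h^0(X,L^m)$, with equality for all $m$ if and only if the stratification is regular. In this case:
\begin{enumerate}
\item[i)] The standard monomials form a basis of $R$. In particular, $L$ is very ample and all $X_p$ are projectively normal.
\item[ii)] The ideal of $X$ has a quadratic Gr\"obner basis, so $R$ is Koszul.
\item[iii)] The $X_p$ and the $x_{e_p}$ form a balanced Seshadri stratification with $\Gamma=\Pi$. Hence $X$ degenerates flatly to $\Proj$ of the fan algebra of $\Pi$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first statement follows from Proposition~\ref{prop:count}, Theorem~\ref{thm:criterion} and Lemma~\ref{lem:LS}.

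Cutting an LS-path at the integral times gives a bijection between $\Pi_m$ and the standard monomials of degree $m$. By Lemma~\ref{lem:V}, the value of such a monomial is the corresponding path. This proves i).

For ii), order the monomials in variables indexed by $\Pi_1$ as follows. First compare degrees. In equal degree, the monomial whose paths have the smaller sum is the larger one. For equal sums, list the paths in decreasing order; the monomial with the lexicographically smaller list is the larger one. This is a monomial order.

A nonstandard product $x_{\ua}x_{\ua'}$ has value at least $\ua+\ua'$. So it is a combination of standard monomials with sums at least $\ua+\ua'$. If one of them has the same sum, its first path is the largest vector of degree one that lies coordinatewise between $0$ and $\ua+\ua'$. This path is then strictly larger than $\ua$ and $\ua'$. Hence $x_{\ua}x_{\ua'}$ is the initial term of its relation. Every nonstandard monomial has a nonstandard quadratic factor, so ii) follows from i).

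Part iii) follows from i), Theorem~\ref{thm:SMT} and \cite[Theorems 11.1 and 12.2]{CFL}. These theorems say that a variety with a Seshadri stratification degenerates flatly to $\Proj$ of the fan algebra of $\Gamma$.
\end{proof}

\begin{coro}
Let $X$ and $X'$ be normal cellular varieties with unibranch cell closures and positive line bundles $L$ and $L'$. Suppose that a homeomorphism matches their cells and the first Chern classes. If $(X,L)$ is regular, then so is $(X',L')$. The two then have the same Hilbert function and a common flat degeneration.
\end{coro}

\begin{proof}
The homeomorphism lifts to a $\CC^*$-equivariant homeomorphism of the cones. Apply Remark~\ref{rem:top} and Theorem~\ref{thm:cells}.
\end{proof}

\section{The cellular Riemann--Roch theorem}\label{sec:RR}

In this section $X$ is any cellular variety and $L$ is positive. We assume neither normality nor that the $X_p$ are unibranch.

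A rank one local system of finite order is an eigenspace in the direct image of the constant sheaf under a cyclic cover. All constructions below commute with the Galois group. So we may apply Section~\ref{sec:hodge} to such local systems, which have Hodge type $(0,0)$. In particular $H^i(\Lambda_{p,q},\cL^a)$, being a stalk of a direct image, has a Hodge filtration, and $F^0$ is the whole space. This defines the numbers $c_{p,q}(a)$ of \eqref{eq:c}. They depend on $a$ modulo $\ZZ$. The proof of Lemma~\ref{lem:jump} shows that they do not depend on the chosen point of the cell $C_q$.

Choose a resolution $\mu_p:Y_p\to X_p$ that is an isomorphism over $C_p$ and has simple normal crossing boundary $E_p$. The divisor $D_p$ of $f_p$ on $Y_p$ is effective with support $E_p$, and $\cO(D_p)=\mu_p^*L$. In the Grothendieck group of coherent sheaves on $X$ put
\[
I_p(a)=[R\mu_{p*}\cO(-\lceil aD_p\rceil)],\qquad J_p(a)=[R\mu_{p*}\cO(-\lfloor aD_p\rfloor-E_p)] .
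\]
If no coefficient of $aD_p$ is an integer, then $\cL^a$ has nontrivial monodromy around all components of $E_p$, and all $c_{p,q}(a)$ vanish. So the sums below are finite.

\begin{lemma}\label{lem:jump}
For $a\in\QQ$ we have $I_p(a)=J_p(a)+\sum_{q<p}c_{p,q}(a)J_q(a)$.
\end{lemma}

\begin{proof}
Replacing $a$ by $a+1$ multiplies both sides by $L^{-1}$. So let $0<a\le1$. Take a general section $h$ of a very ample power $L^n$ with $n\ge2$. Its divisor $H$ pulls back to a smooth divisor transversal to $E_q$ on every $Y_q$. Let $u:X\setminus H\to X$ and $j_q:C_q\setminus H\to X\setminus H$ be the inclusions. Let $\cL_q$ be the local system on $C_q\setminus H$ spanned by $(f_q^n/h)^{a/n}$. Write $[K]$ for the class of $\Omega^0(u_!K)$.

The connection of $\cL_q$ on the trivial bundle is $d-\frac an\,d\log(f_q^n/h)$. Its residue along $H$ is $a/n\in(0,1)$. So its extensions to $Y_q$ with residues in $(0,1]$ and in $[0,1)$ are $\cO(-\lfloor aD_q\rfloor-E_q)$ and $\cO(-\lceil aD_q\rceil)$. By (H3),
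\[
[j_{q!}\cL_q]=J_q(a).
\]

Next we show that $[Rj_{p*}\cL_p]=I_p(a)$. Let $Y'\to Y_p$ be the normalized cyclic cover trivializing $\cL_p$. Let $H'$ and $E'$ be the reduced preimages of $H$ and $E_p$, and let $j'$ be the inclusion of $Y'\setminus(H'\cup E')$ in $Y'\setminus H'$. The pair $(Y',H'\cup E')$ is toroidal. So the stalks of $R^ij'_*\QQ$ have type $(i,i)$, and by (H3) the terms with $i>0$ contribute nothing to $\Omega^0$. The term $i=0$, extended by zero across $H'$, contributes $\cI_{H'}$ by (H2). The relevant eigensheaf of $\cI_{H'}$ is $\cO(-\lceil aD_p\rceil)$, as required.

It remains to decompose $Rj_{p*}\cL_p$ along the cells. On the $\CC^*$-bundle over $X$, the higher direct images of the local system spanned by $f_p^a$ are locally constant on $O_q$, by the Whitney condition. Their monodromy along the $\CC^*$-orbits is the scalar $e^{2\pi ia}$, as it is on $O_p$. These orbits generate $\pi_1(O_q)$. So on $O_q$ the direct images are sums of copies of the local system spanned by $f_q^a$. Twisting by $h^{-a/n}$ shows that
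\[
\mathbb V^i=j_q^*R^ij_{p*}\cL_p
\]
is a sum of copies of $\cL_q$.

Thus $\mathbb V^i$ is an eigenspace in an admissible variation of mixed Hodge structure with finite monodromy. By the theorem of the fixed part, the Hodge filtration on its weight-graded pieces is flat. Their $\gr_F^0$ are therefore sums of copies of $\cL_q$, and their $\gr_F^k$ vanish for $k<0$. By (H3),
\[
[j_{q!}\mathbb V^i]=\dim\gr_F^0H^i(\Lambda_{p,q},\cL^a)\cdot J_q(a).
\]
The lemma now follows from $[Rj_{p*}\cL_p]=[j_{p!}\cL_p]+\sum_{q<p}\sum_i(-1)^i[j_{q!}\mathbb V^i]$.
\end{proof}

\begin{theorem}\label{thm:RR}
For $p\in A$ and $m\ge1$,
\[
[L^m\otimes\DB_{X_p,X_p\setminus C_p}]=\sum_{\substack{p=p_1>\dots>p_k\\0<s_1<\dots<s_{k-1}<m}}\Bigl(\prod_{i=1}^{k-1}c_{p_i,p_{i+1}}(s_i)\Bigr)\,[R\mu_{p_k*}\cO_{Y_{p_k}}].
\]
In particular, the formula of Theorem~\ref{C} holds.
\end{theorem}

\begin{proof}
The step function $I_p$ is continuous from the left, and $J_p$ is its limit from the right. Adding up the jumps given by Lemma~\ref{lem:jump}, we get for $s<m$
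\[
J_p(s)=I_p(m)+\sum_{s<a<m}\ \sum_{q<p}c_{p,q}(a)J_q(a).
\]
Iterate this, starting from $J_p(0)=[\DB_{X_p,X_p\setminus C_p}]$, and use $L^m\cdot I_q(m)=[R\mu_{q*}\cO_{Y_q}]$. This proves the displayed formula. For Theorem~\ref{C}, note that $[\DB_X]=\sum_pJ_p(0)$, and that $\chi(Y_q,\cO)=1$ because $Y_q$ is rational.
\end{proof}

\section{Torus actions}\label{sec:torus}

\subsection{Reduction to intervals of length two}

We return to a unibranch polarized stratification. A \emph{conical slice} at $q\in\hat A$ is a locally closed affine subvariety $N\subseteq\hat X$ with a $\CC^*$-action, subject to three conditions. It is locally cut out by a smooth subvariety of an ambient space that is transversal to all strata. It meets $O_q$ in a single point $x$. The action preserves the sets $N\cap O_p$ and contracts $N$ to $x$. For example, $\hat X$ is a conical slice at $o$.

Near a point of $N$, the stratified space $\hat X$ is homeomorphic to the product of $N$ with a ball. For $p>q$ it follows that $N\cap O_p\simeq\Lambda_{p,q}$. Its closure $N_p=\bigcup_{q\le r\le p}N\cap O_r$ is irreducible of dimension $\ell(p)-\ell(q)$. The function $f_p$ is a unit on $N\cap O_p$, and is therefore homogeneous.

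For a Kummer cover $Z_p^G$, let $N'$ be the normalization of $N_p$ in a component of the induced cover of $N\cap O_p$. A finite cover of $\CC^*$ acts on $N'$ and contracts it to a point $x'$. Put $S=\Proj\CC[N']$. By Remark~\ref{rem:top}, the numbers $\beta$ for $N'$ and for $Z_p^G$ agree above each stratum.

\begin{lemma}\label{lem:cone}
Let $q<p$, and suppose that there is a conical slice at $q$.
\begin{enumerate}
\item[i)] We have $\beta(N',x')=0$ if and only if every rational map from $N'$ to an abelian variety is constant.
\item[ii)] Suppose that $\ell(p)-\ell(q)\ge3$, and that $(p,r)$ and $(r,q)$ are regular whenever $q<r<p$. Then $(p,q)$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
An equivariant resolution $\tilde N$ of $N'$ retracts onto the fibre over $x'$. So $\beta(N',x')=b_1(\tilde N)$ by Lemma~\ref{lem:beta}. The variety $\tilde N$ is smooth and the fibre is projective, so $H^1(\tilde N)$ is pure of weight one. It is therefore the first cohomology of a smooth compactification. This proves i).

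For ii), let $\varphi$ be a rational map from $N'$ to an abelian variety. It is a morphism on $\tilde N$. Since the pairs $(p,r)$ are regular, the fibres of $\tilde N$ over $N'\setminus\{x'\}$ have $b_1=0$, and $\varphi$ contracts them. It also contracts the $\CC^*$-orbits. So it defines a morphism on $S$.

The zero set of $f_p$ supports an ample divisor $B$ on $S$. The components of $B$ are dominated by the varieties $N'$ belonging to pairs $(r,q)$. By i), $\varphi$ is constant on each of them. For an ample class $\theta$ on the abelian variety we get $\varphi^*\theta\cdot B^{\dim S-1}=0$, because $\dim S\ge2$. Hence $\varphi$ is constant.
\end{proof}

Induction on $\ell(p)-\ell(q)$ now gives:

\begin{theorem}\label{thm:two}
Suppose that there is a conical slice at every $q\in A$. Then the stratification is regular if and only if the curves $S$ belonging to the pairs $q<p$ in $\hat A$ with $\ell(p)-\ell(q)=2$ are all rational.\qed
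\end{theorem}

\subsection{The varieties of Braden and MacPherson}

A fixed point of a torus $T$ is \emph{attractive} if some one-parameter subgroup contracts a Zariski neighbourhood to it.

\begin{theorem}\label{thm:BM}
Let $T$ act on a normal cellular variety $X$, preserving the cells. Suppose that there are finitely many one-dimensional orbits and that all fixed points are attractive. Let $L$ be ample and $T$-linearized.
\begin{enumerate}
\item[i)] The bundle $L$ is positive, and the stratification is unibranch and regular. So Theorems~\ref{thm:SMT} and~\ref{thm:cells} apply.
\item[ii)] The number $b_{p,q}$ is the greatest common divisor of the bonds along any maximal chain from $p$ to $q$. The Seshadri stratification is normal and balanced.
\item[iii)] Let $\lambda_q$ be the weight of $f_q$. Then $H^0(X_p,L^m)$ has character $\sum_{\ua} e^{\sum_q a_q\lambda_q}$, where $\ua=\sum a_qe_q$ runs over the LS-paths of degree $m$ supported in $\{q\le p\}$.
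\end{enumerate}
\end{theorem}

Every line bundle on a normal $T$-variety can be linearized, so this implies Theorem~\ref{D}.

\begin{proof}
\emph{Step 1. Positivity and slices.}
The fixed points are isolated. Each cell $C_q$ has Euler characteristic one, so it contains exactly one fixed point $x_q$. Choose an eigensection $g$ of a power of $L$ with $g(x_q)\ne0$, and let $U=\{g\ne0\}$. Choose a one-parameter subgroup contracting a neighbourhood of $x_q$. It contracts a dense open subset of any irreducible affine $T$-stable subvariety through $x_q$. The coordinate ring of that subvariety is then positively graded, so the whole subvariety is contracted. This applies to $U$, to $C_q$ and to $U\cap X_p$ for $p\ge q$.

Every nonempty closed $T$-stable subset of one of these varieties contains $x_q$. So $g$ has no zero on $C_q$, and it vanishes on $X_q\setminus C_q$. Thus $g|_{C_q}$ is a power of $f_q$ up to a scalar, and $L$ is positive. The normalization of $U\cap X_p$ is again the spectrum of a positively graded domain, so it has a single point above $x_q$. Hence $X_p$ is unibranch at $x_q$, and by local triviality along all of $C_q$.

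Embed $U$ equivariantly in a $T$-module contracted to $x_q=0$, and intersect it with a $T$-stable complement of $T_{x_q}C_q$. This subspace is transversal to all strata near $0$ by the Whitney condition, and everywhere by the contraction. The graded module of sections of $L$ on $U$ is projective, hence free. Using an eigenvector as generator, we lift the intersection to a conical slice $N\subseteq\hat X$ with an action of $T$.

\smallskip\noindent\emph{Step 2. Regularity.}
Let $\ell(p)-\ell(q)=2$. For $q\in A$, the surface $N_p$ has only finitely many orbits of dimension at most one. So it has a dense orbit, which is a torus inside $N\cap O_p$. For $q=o$ we have $O_p\cong\CC\times\CC^*$. In both cases all connected finite \'etale covers are rational. Theorem~\ref{thm:two} gives i).

\smallskip\noindent\emph{Step 3. Bonds.}
Let $q<p$ in $A$ with $\ell(p)-\ell(q)\ge2$. For $q<r<p$ put $g_r=\gcd(b_{p,r},b_{r,q})$. We know that $b_{p,q}$ divides $g_r$. We prove equality by induction on $\ell(p)-\ell(q)$.

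The weights of $\CC[N_p]$ span a pointed cone. It has dimension at least two, since there are only finitely many one-dimensional orbits. For an extremal ray, choose a one-parameter subgroup $\eta$ that is nonnegative on the cone and vanishes exactly on the ray. Its fixed locus $\gamma\subseteq N_p$ is the spectrum of the subring of degree zero, so it is irreducible and of positive dimension. The torus acts on $\gamma$ through a quotient of rank one. Hence $\gamma$ is the closure of a one-dimensional orbit, which lies in some stratum $r>q$. If $r=p$, the weight of $f_p$ lies on the ray. So $r<p$ for all rays but at most one.

Take a ray with $r<p$, and let $a=1/g_r$. Form the cover $N'$ for the character $\kappa_p^a$. A multiple of $\eta$ acts on $N'$ and grades $\CC[N']$ nonnegatively. So its fixed locus, which is the preimage of $\gamma$, is irreducible. On the other hand, $\kappa_p^a$ is unramified at $r$, and $\kappa_r^a$ is trivial on $N\cap O_r$. Hence the preimage of $\gamma\setminus\{x\}$ consists of $\deg(N'/N_p)$ disjoint copies of it. The degree is therefore one. This means $ab_{p,q}\in\ZZ$, so $b_{p,q}=g_r$ for this $r$.

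If $\ell(p)-\ell(q)=2$, then $N_p$ is an affine toric surface, and all its invariant curves come from extremal rays. So every $r$ arises in this way.

If $\ell(p)-\ell(q)\ge3$ and $q<r<r'<p$, the induction hypothesis gives
\[
g_r=\gcd(b_{p,r'},b_{r',r},b_{r,q})=g_{r'}.
\]
The boundary of $\Proj\CC[N_p]$ supports an ample divisor on a variety of dimension at least two, so it is connected. Hence the open interval between $q$ and $p$ is connected, and $g_r$ is independent of $r$. This proves the equality. Part ii) follows from Lemma~\ref{lem:LS} and Corollary~\ref{cor:normal}.

\smallskip\noindent\emph{Step 4. Weights.}
A finite cover of $T$ acts on each Kummer cover, and the maps $\rho_q$ are equivariant. So all lifts in the proof of Theorem~\ref{thm:SMT} can be chosen as eigenvectors. Let $n$ be a common denominator of the $a_q$. Then $x_{\ua}^n$ and $\prod x_{e_q}^{na_q}$ span the same leaf of the $T$-invariant quasi-valuation $\cV$. Also $x_{e_q}$ restricts to $f_q$ on $X_q$. Hence $x_{\ua}$ has weight $\sum a_q\lambda_q$, and iii) follows.
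\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Schubert varieties}

A flag variety $G/P$ with its Bruhat cells satisfies the assumptions of Theorem~\ref{thm:BM}; see \cite[Section 2]{BM}. The bonds are given by Chevalley's formula. By part ii), which in this case is a result of Dehy \cite{De}, Definition~\ref{def:LS} gives the classical LS-paths. So Littelmann's character formula, the normality of Schubert varieties and their standard monomial theory follow in characteristic zero without any representation theory.

The theorem also applies to the Schubert varieties of any Kac--Moody group. They are normal \cite[Theorem 8.2.2]{Ku}, and their cells are $T$-modules whose weights are pairwise non-proportional real roots. Each fixed point is attractive for a Weyl conjugate of a regular dominant coweight. We do not need the symmetrizability assumed in \cite{L2,CFL2}.

More generally, Theorem~\ref{thm:BM} covers every smooth projective $T$-variety with attractive fixed points and finitely many invariant curves for which some Bia{\l}ynicki-Birula decomposition is a Whitney stratification. For conditions under which such a decomposition is a stratification, see \cite{GL}.

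\subsection{Normal crossings}

Let $X$ be smooth, and consider a polarized stratification by the connected strata of a simple normal crossing divisor. For $q\in A$, the group $\pi_1(\Lambda_{p,q})$ is free abelian on the meridians, so $(p,q)$ is regular. Suppose that every one-dimensional stratum is $\CC$ or $\CC^*$. Then Lemma~\ref{lem:cone}, applied at the vertex, shows that the stratification is regular.

For instance, take a smooth cubic surface with a triangle of lines, and $L=-K_X$. The functions $f_p$ have degree one on the surface and at the three points, and degree two on the lines. All bonds are one. There are $1+3=4$ paths of degree one and $1+3+3+3=10$ paths of degree two, in agreement with $h^0(L)$ and $h^0(L^2)$.

\subsection{A surface with the bonds of the projective plane}\label{ex:E8}

Let $X$ be the surface $y^2+x^3+w^5z=0$ in the weighted projective space where $w,z,x,y$ have degrees $1,1,2,3$. Put $L=\cO(1)$. This is a del Pezzo surface of degree one. Its only singular point $C_0=\{[0:1:0:0]\}$ has type $E_8$. The other cells are $C_2=\{w\ne0\}\cong\CC^2$ and the smooth part $C_1\cong\CC$ of the cuspidal curve $w=0$.

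Both bonds are one, as for $\mathbb P^2$. So there are $\binom{m+2}2$ LS-paths of degree $m$, whereas
\[
h^0(X,L^m)=\chi(X,L^m)=\binom{m+2}2-m .
\]
Theorem~\ref{C} accounts for the difference. The Milnor fibre of $w$ at the singular point is an elliptic curve minus a point. The eigenvalues of its monodromy on $H^1$ are the two primitive sixth roots of unity, and one of the two eigenspaces has type $(0,1)$. Hence $c_{2,0}(a)=-1$ for exactly one of the classes $a=\pm\frac16$ modulo $\ZZ$. This contributes $-1$ for each unit interval in $(0,m)$.

\section*{List of notations}

\noindent
\begin{tabular}{@{}ll}
$C_p$, $X_p$, $O_p$, $Z_p$ & stratum, its closure, stratum of the cone, its normalized closure\\
$\Lambda_{p,q}$, $b_{p,q}$ & link and bond\\
$\kappa_p^a$, $\psi_q$ & monodromy of $f_p^a$, specialization of a character\\
$\Pi$, $Z_p^G$, $\beta$ & set of paths, abelian cover, local first Betti number\\
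$M(\psi)$, $M^\circ(\psi)$ & eigenfunctions, and those vanishing on the boundary\\
$c_{p,q}(a)$ & local term of the Riemann--Roch formula
\end{tabular}

\end{document}
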